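\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\KF}{K_{\mathcal{F}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\sq}[1]{\langle #1\rangle}

\begin{document}

\title[Abundance for foliations by curves]{Abundance for non-parabolic foliations by curves of numerical dimension one}
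\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a foliation by curves with canonical singularities on a projective variety of any dimension, whose canonical divisor is nef of numerical dimension one. When $\F$ has a hyperbolic leaf, we show that either $\F$ is abundant, or it lies over a tautological foliation of an irreducible quotient of a polydisc. This extends to higher dimensions the description, due to Brunella and McQuillan, of the failure of abundance on surfaces. The hypothesis on the leaves is automatic on varieties of general type, and it cannot be removed in general.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety of dimension $n\geq 2$, and let $\F$ be a foliation by curves on $X$ with canonical singularities, such that $\KF$ is $\mathbb{Q}$-Cartier and nef. We call $\F$ {\it abundant} if the Kodaira dimension $\kappa(\KF)$ equals the numerical dimension $\nu(\KF)$. We call $\F$ {\it non-parabolic} if the induced foliation on some resolution of $X$ has a hyperbolic leaf (see \S\ref{sec:poincare}). This holds whenever the entire curves tangent to $\F$ do not cover a non-empty Zariski open set.

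Let $\D$ be the unit disc. For an irreducible lattice $\Gamma\subset\Aut(\D)^m$, the discs $\D\times\{\text{point}\}$ define a foliation by curves on $\D^m/\Gamma$, the {\it tautological foliation}. For $m\geq 2$ these are the standard examples with $\nu=1$ and $\kappa=-\infty$. Our main result says that they account for all non-parabolic ones.

\begin{theorem}\label{thm:main1}
Let $X$ and $\F$ be as above. Assume that $\F$ is non-parabolic and that $\nu(\KF)=1$. Then one of the following holds:\\
$(i)$ $\kappa(\KF)=1$.\\
$(ii)$ $\kappa(\KF)=-\infty$, and there exist an integer $2\leq m\leq n$, an irreducible arithmetic lattice $\Gamma\subset\Aut(\D)^m$, and a dominant rational map $\Psi\colon X\dashrightarrow\D^m/\Gamma$ which sends almost every leaf of $\F$ to a leaf of the tautological foliation, by a local isometry of the Poincar\'e metrics.
\end{theorem}

Most of the proof takes place on a resolution and does not use projectivity. For a foliation by curves $\F$ on a compact K\"ahler manifold $(X,\omega)$, with arbitrary singularities, consider the following condition:
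\begin{description}
\item[Condition $(*)$] $c_1(\KF)=\alpha+\{E\}$, where $\alpha$ is a nef class with $\int_X\alpha^2\wedge\omega^{n-2}=0$, and $E$ is an effective $\R$-divisor such that $S\geq[E]$ for every closed positive current $S$ in $c_1(\KF)$.
\end{description}

\begin{theorem}\label{thm:main2}
Let $X$ be a connected compact K\"ahler manifold, and let $\F$ be a foliation by curves on $X$ which has a hyperbolic leaf and satisfies {\bf Condition $(*)$}. Then there is an $\F$-invariant hypersurface $Z$, possibly empty, with the following property. All leaves in $U:=X\setminus(Z\cup\Sing\F)$ are hyperbolic, and their Poincar\'e metrics are induced by a holomorphic submersion $f\colon\widetilde U\to\D$ from the universal covering, equivariant under a representation $\rho\colon\pi_1(U)\to\Aut(\D)$. Moreover, one of the following holds:
\begin{description}
\item[Case I] The image of $\rho$ is discrete and $\kappa(\KF)=1$. There is a fibration $\Phi\colon X\to C$ over a compact Riemann surface such that $\alpha$ is proportional to the class of a fiber and $d\Phi\wedge df=0$.
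\item[Case II] The image of $\rho$ is dense and $\kappa(\KF)=-\infty$.
\end{description}
\end{theorem}

On varieties of general type, no hypothesis on the leaves is needed:

\begin{corollary}\label{cor:main}
Let $X$ and $\F$ be as at the beginning of this section, with $\nu(\KF)=1$. If a resolution of $X$ is of general type, then $(i)$ or $(ii)$ of Theorem \ref{thm:main1} holds.
\end{corollary}

Our motivation is the abundance problem for foliations. On surfaces, McQuillan \cite{M1} and Brunella \cite{B1} proved that abundance fails exactly for the Hilbert modular foliations, which have $\nu=1$. In higher dimensions, minimal models of foliations by curves are constructed in \cite{M2} and, for threefolds, in \cite{CS}. To our knowledge, no counterpart of the theorem of Brunella and McQuillan was known in any dimension $n\geq3$. The closest result is Touzet's theorem \cite{T} that the conormal bundle of a codimension one foliation, when pseudo-effective, is abundant unless the foliation is pulled back from a quotient of a polydisc. There the codimension one foliation is given, whereas here it has to be constructed. Note that we do not classify parabolic foliations. Theorem \ref{thm:main1} is false for them, see Example \ref{ex:parabolic}.

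As in \cite{B1}, the codimension one foliation is the kernel of the curvature current of the leafwise Poincar\'e metric. On a surface, McQuillan's theory of entire curves shows beforehand that the non-hyperbolic leaves are algebraic, and this leads to the continuity of the metric. In higher dimensions we only know that these leaves form a pluripolar set, which might be dense. We therefore start from a measurable $(1,0)$-form $s$ defining the kernel, and show that $s$ is holomorphic wherever it is square integrable. If $s$ is not square integrable, even after allowing poles along a divisor, then a weighted integration by parts and the Hodge index theorem produce an $\F$-invariant closed positive current in $c_1(\KF)$. When $\kappa(\KF)\leq0$, we exclude such a current by Koebe's distortion theorem, combined with a version for currents of an argument of Koike \cite[\S3.1]{K}. The arithmetic lattice finally comes from the theorem of Corlette and Simpson \cite{CoS}, as in \cite{T}.

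The paper is organized as follows. In \S2 we recall what we need on currents and on the Poincar\'e metric. In \S3 we define the form $s$ and study it locally. In \S4 we rule out invariant currents. In \S5 we prove that $s$ is meromorphic. In \S6 we prove Theorems \ref{thm:main1} and \ref{thm:main2} and Corollary \ref{cor:main}. In \S7 we give examples.

\section{Preliminaries}

In \S\S2--5, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n\geq2$.

\subsection{On closed positive currents}
We set $dd^c:=\frac{\sqrt{-1}}{2\pi}\del\delbar$, and $\sq{\sigma}:=\frac{\sqrt{-1}}{2\pi}\sigma\wedge\overline\sigma$ for a $(1,0)$-form $\sigma$, so that $du\wedge d^cu=\sq{\del u}$. For real $(1,1)$-classes we write
\[
a\cdot b:=\int_Xa\wedge b\wedge\omega^{n-2},
\]
and we use the same notation for closed $(1,1)$-currents and for divisors. The Lebesgue decomposition of a positive current is written $S=S_{\rm ac}+S_{\rm s}$. We abbreviate plurisubharmonic to psh, and put $\chi(x):=\log(1+e^x)$.

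\begin{lemma}\label{lem:basic}
$(i)$ If $a\neq0$, $a\cdot a=a\cdot b=0$ and $b\cdot b\geq0$, then $b\in\R a$.\\
$(ii)$ If $S$ and $S'$ are closed positive $(1,1)$-currents and $S$ has no mass on hypersurfaces, then $S\cdot S'\geq0$.\\
$(iii)$ If a smooth form $\theta$ represents a K\"ahler class, then every $\theta$-psh function is a decreasing limit of smooth $\theta$-psh functions.\\
$(iv)$ Let $u$ and $u'$ be psh functions on a domain, neither identically $-\infty$. Then $\mathbf{1}_{\{u>-\infty\}}dd^cu$ is closed, $e^{u/2}\in W^{1,2}_{\rm loc}$, and
\begin{gather}
dd^ce^u=e^u\,(dd^cu+\sq{\del u}),\label{eq:exp}\\
dd^c\log(e^u+e^{u'})\geq\chi''(u'-u)\,\sq{\del(u'-u)}.\label{eq:logexp}
\end{gather}
\end{lemma}

\begin{proof}
$(i)$ is the Hodge index theorem. For $(ii)$, by \cite{D1} the class $\{S\}+\ve\{\omega\}$ contains a closed positive current which is smooth outside an analytic set of codimension at least two. Its product with $S'$ is defined and positive \cite[III, \S4]{D2}. Assertion $(iii)$ is in \cite{BK}. The closedness in $(iv)$ is the case of one factor in \cite[Theorem 1.8]{BEGZ}. Formula \eqref{eq:exp} holds for bounded $u$ by Bedford--Taylor convergence, and in general by applying it to $\max(u,-k)$ and letting $k\to\infty$. Inequality \eqref{eq:logexp} is a direct computation for smooth functions, and follows in general by convolution and Fatou's lemma.
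\end{proof}

\subsection{On the leafwise Poincar\'e metric}\label{sec:poincare}
Let $\F$ be a foliation by curves on $X$. It is locally generated by holomorphic vector fields $v$ vanishing on a set $\Sing\F$ of codimension at least two. Put $X^0:=X\setminus\Sing\F$. A {\it flow box} is a chart $(z_1,\dots,z_{n-1},w)$ of $X^0$ in which $v=\del/\del w$. Its {\it plaques} are the sets $\{z=\text{constant}\}$.

A {\it weight} on $\KF$ is a collection of functions $\vp$, one for each local generator $v$, such that $\vp$ changes to $\vp+\log|g|^2$ when $v$ changes to $gv$. The currents $dd^c\vp$ of psh weights are exactly the closed positive currents in $c_1(\KF)$. A closed positive $(1,1)$-current $S$ is {\it invariant} if $S(v,\overline v)=0$ on $X^0$. By positivity, $S$ then involves only the $dz_j\wedge d\overline{z_k}$ in a flow box.

We use leaves in the sense of Brunella \cite[\S4]{B3}: certain punctures of the usual leaves in $X^0$, the vanishing ends, are filled in. A leaf is {\it hyperbolic} if it is uniformized by $\D$. It then carries the metric induced by $2|d\zeta|^2/(1-|\zeta|^2)^2$. The other leaves are given the zero metric. Let $\vp:=\log\|v\|^2$ be the resulting weight. We call a leaf {\it good} if it is hyperbolic and has no vanishing end. A good leaf lies in $X^0$ and is complete for the metric $e^\vp|dw|^2$.

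\begin{theorem}[Brunella \cite{B2}, {\cite[\S\S4, 6]{B3}}]\label{thm:brunella}
Assume that $\F$ has a hyperbolic leaf. Then $\vp$ is psh on $X^0$ and not identically $-\infty$, so it extends to a psh weight on $X$. Almost every point of $X$ lies on a good leaf.
\end{theorem}

The last assertion is read off from the construction. The non-hyperbolic leaves lie in $\{\vp=-\infty\}$. The universal coverings of the leaves through a small transversal form an $n$-dimensional manifold with a meromorphic map to $X$. Vanishing ends occur only at the indeterminacy set of this map, which has codimension at least two and so meets only a null set of fibers.

With our normalization, on every flow box we have
\begin{equation}\label{eq:liouville}
\vp_{w\overline w}=e^\vp.
\end{equation}

\subsection{On the curvature current}
From here to the end of \S5, we assume that $\F$ has a hyperbolic leaf and satisfies {\bf Condition $(*)$}. Put
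\[
P:=\{\vp=-\infty\},\qquad T:=\mathbf 1_{X\setminus P}\,dd^c\vp,\qquad R:=\mathbf 1_P\,dd^c\vp .
\]
The currents $T$ and $R$ are closed and positive. Since $P$ is a null set, \eqref{eq:liouville} shows that $R$ is invariant and that $T(v,\overline v)=e^\vp$. In particular $T\neq0$. Since $dd^c\vp\geq[E]$, we have $\Supp E\subset P$ and $R\geq[E]$.

The class $\alpha=\{T\}+\{R-[E]\}$ is non-zero and nef, and $\alpha\cdot\alpha=0$. Hence
\begin{equation}\label{eq:orth}
\alpha\cdot T=\alpha\cdot(R-[E])=0 .
\end{equation}
The current $T$ has no mass on hypersurfaces, so $T\cdot T\geq0$. By Lemma \ref{lem:basic} $(i)$, {\it the class $\{T\}$ is a positive multiple of $\alpha$}. We write
\[
T=\theta+dd^c\psi,\qquad \theta\ \text{smooth},\quad \sup_X\psi=-1 .
\]
Locally, $\vp-\psi$ is the sum of a potential of $R$ and a smooth function. Thus $\vp\leq\psi+C$ locally, and $\psi$ is finite outside $P$.

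\section{The kernel of the curvature current}

\subsection{Currents orthogonal to $\alpha$}

\begin{lemma}\label{lem:key}
Let $S$ be a closed positive $(1,1)$-current with $\alpha\cdot S=0$.\\
$(i)$ $S_{\rm ac}\wedge T_{\rm ac}\wedge\omega^{n-2}=0$ almost everywhere.\\
$(ii)$ If $S_{\rm s}(v,\overline v)=0$ on $X^0$, then $S_{\rm s}$ is carried by $P$.
\end{lemma}

\begin{proof}
Take balls $B'\Subset B$ which are relatively compact in a flow box. For a psh function $u$ on $B$, put
\[
M(u):=\big(4e^{u/2}dd^ce^{u/2}-dd^ce^u\big)\wedge S\wedge\omega^{n-2}.
\]
As $e^{u/2}$ and $e^u$ are locally bounded and psh, this measure is well defined and is continuous along decreasing sequences \cite[III, Theorem 3.7]{D2}. For smooth $u$ it equals $e^udd^cu\wedge S\wedge\omega^{n-2}$. In particular it is always positive.

Let $0<\ve\leq1$, and let $h$ be a potential of $\theta+\ve\omega$ on $B$, bounded independently of $\ve$. Put $u:=h+\psi$. By Lemma \ref{lem:basic} $(iii)$, $\psi$ is a decreasing limit of smooth negative $(\theta+\ve\omega)$-psh functions $\psi_m$. Then
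\[
\int_BM(h+\psi_m)\leq C\,(T+\ve\omega)\cdot S=C\ve\,(\omega\cdot S),
\]
so the same bound holds for $M(u)$. Now approximate $u$ by its convolutions $u_\delta$ instead. They decrease to $u$ and satisfy $u_\delta\geq\psi-C$ and $dd^cu_\delta\geq T_\delta$, where $T_\delta$ is the convolution of $T$. Since $\ve$ is arbitrary, we obtain
\begin{equation}\label{eq:vanish}
\lim_{\delta\to0}\int_{B'}e^\psi\,T_\delta\wedge S\wedge\omega^{n-2}=0 .
\end{equation}
As $T_\delta\to T_{\rm ac}$ almost everywhere, Fatou's lemma gives $(i)$.

In $(ii)$, the current $S_{\rm s}$ involves only the $dz_j\wedge d\overline{z_k}$. Hence $T_\delta\wedge S_{\rm s}\wedge\omega^{n-2}\geq c\,T_\delta(v,\overline v)\,S_{\rm s}\wedge\omega^{n-1}$ for a constant $c>0$. The function $T_\delta(v,\overline v)$ is the convolution of the psh function $e^\vp$, so it is at least $e^\vp$ everywhere. By \eqref{eq:vanish}, $e^{\psi+\vp}S_{\rm s}=0$ on $B'$. This proves $(ii)$, because $S$ has no mass on $\Sing\F$.
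\end{proof}

\begin{proposition}\label{prop:s}
$(i)$ The current $T$ is absolutely continuous, and $T=e^\vp\sq{s}$ for a measurable $(1,0)$-form $s$ with $s(v)=1$.\\
$(ii)$ Let $S$ be a closed positive current in $c_1(\KF)$. Then $S_{\rm ac}$ is almost everywhere a multiple of $\sq{s}$. If $S$ is invariant, it is carried by $P$.\\
$(iii)$ Let $\vp'$ be a psh weight on $\KF$ and $u:=\vp'-\vp$. Then $\del u=v(u)\,s$ almost everywhere.
\end{proposition}

\begin{proof}
$(i)$ Apply Lemma \ref{lem:key} to $S=T$. The singular part of $T$ is carried by $P$, hence vanishes. Moreover, $T$ has rank at most one almost everywhere, and $T(v,\overline v)=e^\vp$.

$(ii)$ The current $S-[E]$ is positive and lies in $\alpha$, so Lemma \ref{lem:key} applies to it. Thus $S_{\rm ac}$ vanishes on $\ker s$, and so $S_{\rm ac}=S_{\rm ac}(v,\overline v)\sq{s}$. If $S$ is invariant, then $S_{\rm ac}=0$, and both $S-[E]$ and $[E]$ are carried by $P$.

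$(iii)$ We argue as Koike does for smooth semi-positive forms in \cite[\S3.1]{K}. The function $\log(e^\vp+e^{\vp'})$ is again a psh weight on $\KF$. By \eqref{eq:logexp} and $(ii)$, the form $\sq{\del u}$ is almost everywhere a multiple of $\sq{s}$.
\end{proof}

The local forms $s$ define a global measurable section $s\otimes v$ of $\Omega^1_X\otimes\KF^{-1}$, which we also denote by $s$.

\subsection{Computation in a flow box}
Write $s=dw+\sum_ja_jdz_j$ and $b_j:=e^\vp a_j$. Subscripts $j$ and $\overline k$ on $\vp$ denote derivatives in $z_j$ and $\overline{z_k}$. Omitting the factor $\sqrt{-1}/2\pi$, the coefficients of $T$ are
\[
T_{w\overline w}=e^\vp,\qquad T_{j\overline w}=b_j=\vp_{j\overline w},\qquad T_{j\overline k}=a_j\overline{b_k}.
\]
Both $e^{\vp/2}a_j$ and $e^{\vp/2}d\vp$ are in $L^2_{\rm loc}$. Hence $b_j\in L^2_{\rm loc}$ and $b_j\,d\vp\in L^1_{\rm loc}$.

The next computation is a weak form of a known identity for the curvature of families of hyperbolic metrics (compare \cite{B1}, \cite{S}).

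\begin{lemma}\label{lem:plaque}
The functions $a_j$ are holomorphic on almost every plaque, and $\delbar b_j=b_j\,\delbar\vp$ in the sense of distributions.
\end{lemma}

\begin{proof}
Fix $j$ and write $a=a_j$, $b=b_j$. Differentiate \eqref{eq:liouville}, and use $dT=0$, \eqref{eq:exp} and $e^\vp R=0$. This gives
\begin{equation}\label{eq:two}
(\vp_j)_{w\overline w}=e^\vp\vp_j,\qquad
(T_{j\overline j})_{w\overline w}=(e^\vp)_{j\overline j}=e^\vp\big(T_{j\overline j}+|\vp_j|^2\big).
\end{equation}
The outer terms of these equations involve only $w$-derivatives of locally integrable functions. By Fubini's theorem, the equations hold on almost every plaque. On such a plaque $\vp$ is smooth, hence so are $\vp_j$, $b=\del_{\overline w}\vp_j$ and $a$. We have $\del_wb=e^\vp\vp_j$.

Put $A:=\del_{\overline w}a$ and $H:=e^\vp\overline A=\del_w\overline b-\vp_w\overline b$. Then
\[
\del_{\overline w}H=\del_w(e^\vp\vp_{\overline j})-e^\vp\overline b-\vp_we^\vp\vp_{\overline j}=0 .
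\]
From $T_{j\overline j}=\overline a\,b$ we get $\del_wT_{j\overline j}=Ha+\overline b\,\vp_j$. Therefore
\[
(T_{j\overline j})_{w\overline w}=HA+e^\vp|\vp_j|^2+|b|^2=e^\vp\big(|A|^2+|\vp_j|^2+T_{j\overline j}\big).
\]
Comparing with \eqref{eq:two} gives $A=0$.

It follows that, on almost every plaque,
\[
\del_{\overline w}b_j=b_j\vp_{\overline w},\qquad \del_{\overline w}T_{j\overline k}=a_j\,\del_{\overline w}\overline{b_k}=b_j\vp_{\overline k}.
\]
All terms are locally integrable, so these identities hold in the sense of distributions on the flow box. Finally, $\del_{\overline k}b_j=\del_{\overline w}T_{j\overline k}$ because $T$ is closed.
\end{proof}

\begin{lemma}\label{lem:q}
The function $q:=\vp_{ww}-\frac12\vp_w^2$ is holomorphic on the flow box.
\end{lemma}

\begin{proof}
Since $\delbar\vp_w=e^\vp\overline s\in L^2_{\rm loc}$, we have $\vp_w\in W^{1,2}_{\rm loc}$. So $q$ is locally integrable and the chain rule applies. We get $\del_{\overline w}q=\del_we^\vp-\vp_we^\vp=0$. We also get $\del_{\overline j}q=\del_w\overline{b_j}-\vp_w\overline{b_j}$, which vanishes by Lemma \ref{lem:plaque}.
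\end{proof}

On a good leaf with uniformizing coordinate $\zeta\in\D$, we have $e^\vp=2|\zeta_w|^2/(1-|\zeta|^2)^2$. Hence $q$ is the Schwarzian derivative $\{\zeta,w\}$ there.

\begin{lemma}\label{lem:L2}
The form $s$ is holomorphic on any open subset of $X^0$ on which it is locally square integrable.
\end{lemma}

\begin{proof}
For $0<\ve<1$, the function $1/(\ve+e^\vp)$ is bounded and lies in $W^{1,2}_{\rm loc}$. Mollifying it, we see that the product rule applies to its product with $b_j$. By Lemma \ref{lem:plaque},
\[
\delbar\,\frac{b_j}{\ve+e^\vp}=a_j\,\sigma_\ve,\qquad\sigma_\ve:=\chi''(\vp-\log\ve)\,\delbar\vp .
\]
The psh functions $\log(\ve+e^\vp)$ are bounded in $L^1_{\rm loc}$. Since $\chi''\leq1$, inequality \eqref{eq:logexp} shows that $\sigma_\ve$ is bounded in $L^2_{\rm loc}$. It tends to zero almost everywhere as $\ve\to0$, hence weakly in $L^2_{\rm loc}$. As $a_j\in L^2_{\rm loc}$, the right hand side tends to zero as a distribution. As $b_j/(\ve+e^\vp)\to a_j$ in $L^2_{\rm loc}$, we obtain $\delbar a_j=0$.
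\end{proof}

\section{Invariant currents in the canonical class}

The aim of this section is the following:

\begin{proposition}\label{prop:noinv}
Assume that $\kappa(\KF)\leq0$. Then $\kappa(\KF)=-\infty$, and $c_1(\KF)$ contains no invariant closed positive current.
\end{proposition}

\subsection{The affine structure of an invariant current}
Let $S=dd^c\vp'$ be an invariant closed positive current in $c_1(\KF)$. In a flow box, $p:=\vp'_w$ is holomorphic, because $S$ has no component involving $dw$. On each plaque, the equation $t_{ww}/t_w=p$ determines a coordinate $t$ up to affine maps, independently of the flow box. On the universal covering $\D$ of a good leaf, $t$ continues to a locally injective holomorphic function $t(\zeta)$. We call $S$ {\it univalent} if $t$ is injective for almost every good leaf.

Since $\{t,w\}=p_w-\frac12p^2$, the expression
\begin{equation}\label{eq:Q}
Q:=\big(q-p_w+\tfrac12p^2\big)\,dw^2
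\end{equation}
equals $\{\zeta,t\}\,dt^2$ on good leaves, and so does not depend on the flow box. By Lemma \ref{lem:q} and Hartogs' theorem, $Q\in H^0(X,\KF^2)$.

\begin{lemma}\label{lem:univalent}
If $\kappa(\KF)=-\infty$, every invariant closed positive current in $c_1(\KF)$ is univalent. If $\kappa(\KF)=0$, then $c_1(\KF)$ contains a univalent invariant closed positive current.
\end{lemma}

\begin{proof}
In the first case $Q=0$, so $t$ is a M\"obius function of $\zeta$.

In the second case, take a non-zero $\sigma=g\,dw^m\in H^0(X,\KF^m)$ and put $\vp':=\frac1m\log|g|^2$. With $p=g_w/(mg)$, formula \eqref{eq:Q} defines a meromorphic section $Q$ of $\KF^2$ such that $\sigma^2Q$ is holomorphic. The sections $(\sigma^2Q)^m$ and $\sigma^{2m+2}$ lie in the same one-dimensional space. Hence $Q^m=c\,\sigma^2$ for a constant $c$, and $Q$ is holomorphic.

Suppose that $\sigma$ vanishes to order $k\geq1$ along a non-invariant hypersurface. Near a general point we may take it to be $\{w=0\}$. Then $Q$ has a double pole with coefficient $k/m+k^2/(2m^2)\neq0$, which is impossible. So $S=\frac1m[\operatorname{div}\sigma]$ is invariant.

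On a good leaf not contained in $\operatorname{div}\sigma$, the section $\sigma$ is a non-zero constant times $dt^m$. Thus $\{\zeta,t\}$ is constant. It follows that $\zeta$ is a M\"obius function of $t$, or of $e^{\lambda t}$ for some $\lambda\in\C$, on the whole of $\D$. In both cases $t$ is injective.
\end{proof}

\subsection{Proof of Proposition \ref{prop:noinv}}
By Lemma \ref{lem:univalent}, it is enough to show that no univalent invariant current $S=dd^c\vp'$ exists in $c_1(\KF)$. Suppose that one does, and put $u:=\vp'-\vp$. On almost every good leaf, Koebe's distortion theorem gives
\[
(1-|\zeta|^2)\,|u_\zeta|=\Big|(1-|\zeta|^2)\frac{t''(\zeta)}{t'(\zeta)}-2\overline\zeta\Big|\leq4 .
\]
That is, $|v(u)|^2\leq8e^\vp$ almost everywhere. By Proposition \ref{prop:s} $(iii)$, this bound along the leaves controls the whole gradient: $\sq{\del u}\leq8T$. Hence $du\in L^2(X)$.

On the other hand, $dd^cu=S-R-T$, where $S$ and $R$ are carried by $P$ by Proposition \ref{prop:s} $(ii)$. Let $h\leq-1$ be the difference of $\vp$ and a smooth weight. It is $A\omega$-psh for some $A>0$, and $\{h=-\infty\}=P$. Let $h_m$ be smooth negative $A\omega$-psh functions decreasing to $h$. For $k>0$,
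\[
\int_{\{h_m>-2k\}}\sq{\del h_m}\wedge\omega^{n-1}=-\int_X\max(h_m,-2k)\,dd^ch_m\wedge\omega^{n-1}\leq2kA\int_X\omega^n .
\]
Take a smooth function $\lambda\colon\R\to[0,1]$ which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. The estimate above gives $\|d\lambda(h_m/k)\|_{L^2}\leq Ck^{-1/2}$. Integrating by parts, we get
\[
\Big|\int_X\lambda(h_m/k)\,(S-R-T)\wedge\omega^{n-1}\Big|\leq Ck^{-1/2}\|du\|_{L^2}.
\]
Let $m\to\infty$. Since $\lambda(h/k)$ vanishes on $P$, the terms with $S$ and $R$ disappear. Letting $k\to\infty$ then gives $\int_XT\wedge\omega^{n-1}=0$, a contradiction. \qed

\section{Meromorphic extension of the kernel}

In this section we show the following:

\begin{theorem}\label{thm:mero}
The section $s$ is meromorphic on $X$, and $R$ is the current of integration along an $\R$-divisor.
\end{theorem}

By Proposition \ref{prop:noinv}, either $\kappa(\KF)\geq1$ or $\kappa(\KF)=-\infty$. We treat the two cases separately.

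\subsection{The case $\kappa(\KF)\geq1$}\label{sec:fibration}
Take a pencil in some $|m\KF|$, and let $M$ be a general member of its moving part. Then $M$ has no component in common with $E$. So $\frac1m[M]$ is dominated by a closed positive current in $\alpha$, and $\alpha\cdot M=0$. Two general members have no common component, so $M\cdot M\geq0$. By Lemma \ref{lem:basic} $(i)$, $\{M\}$ is proportional to $\alpha$. Hence $M\cdot M=0$, and the moving part has no base point.

Let $\Phi\colon X\to C$ be the Stein factorization of the resulting morphism to $\mathbb P^1$. The class of its fibers is proportional to $\alpha$. By the same argument, any other pencil in any $|m\KF|$ defines a morphism whose fibers have zero product with those of $\Phi$, so it factors through $\Phi$. Thus $\kappa(\KF)=1$.

Let $\omega_C$ be a K\"ahler form on $C$. By \eqref{eq:orth}, both $T$ and $R-[E]$ have zero wedge product with $\Phi^*\omega_C\wedge\omega^{n-2}$. The first fact gives $d\Phi=d\Phi(v)\,s$ almost everywhere. So $d\Phi(v)\not\equiv0$, and $s=d\Phi/d\Phi(v)$ is meromorphic. Since $R-[E]$ is invariant, the second fact shows that it is supported in the hypersurface $\{d\Phi(v)=0\}$. This proves Theorem \ref{thm:mero} in this case.

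\subsection{The case $\kappa(\KF)=-\infty$}
Let $\mathcal C$ be the cone of invariant closed positive currents $S$ with $\alpha\cdot S=0$. It contains $R-[E]$.

\begin{lemma}\label{lem:cone}
The cone $\mathcal C$ is generated by finitely many prime divisors. There is an effective $\R$-divisor $D$ such that $D\cdot S<0$ for every non-zero $S\in\mathcal C$.
\end{lemma}

\begin{proof}
First, $S\cdot S<0$ for every non-zero $S\in\mathcal C$. Otherwise $\{T\}=c\{S\}$ for some $c>0$ by Lemma \ref{lem:basic} $(i)$. Then $cS+R$ is an invariant current in $c_1(\KF)$, which contradicts Proposition \ref{prop:noinv}.

Every term in the Siu decomposition of $S\in\mathcal C$ belongs to $\mathcal C$. By Lemma \ref{lem:basic} $(ii)$, the term with no mass on hypersurfaces is therefore zero. Let $D_i$ be the prime divisors in $\mathcal C$. A non-zero finite real combination of them can be written $A-B$, with $A$ and $B$ effective and without common component. Then
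\[
(A-B)\cdot(A-B)\leq A\cdot A+B\cdot B<0 .
\]
So the classes of the $D_i$ are linearly independent, hence finite in number, and their intersection matrix is negative definite.

Let $D=A-B$ be the combination with $D\cdot D_i=-1$ for all $i$. We have $D\cdot B=A\cdot B-B\cdot B\geq0$, which forces $B=0$. (If $\mathcal C=\{0\}$, we take $D=0$.)
\end{proof}

In particular $R$ is an $\R$-divisor. Write $[D]=\theta_D+dd^c\psi_D$, with $\theta_D$ smooth and $\psi_D\leq0$. The following estimate is the main step. If it fails, the mass of $e^{\psi_D-\psi}T$ concentrates where the Poincar\'e metric is small, and we extract a closed current from it, in the manner of the construction of Ahlfors currents.

\begin{proposition}\label{prop:estimate}
We have $\displaystyle\int_Xe^{\psi_D-\psi}\,T\wedge\omega^{n-1}<\infty$.
\end{proposition}

\begin{proof}
Assume that the integral is infinite. We will show that, for each $0<\tau<1$, there is an invariant closed positive current $S_\tau$ such that
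\begin{equation}\label{eq:Stau}
\int_XS_\tau\wedge\omega^{n-1}=1,\qquad T\cdot S_\tau\leq\tau\,D\cdot S_\tau .
\end{equation}
This gives a contradiction. Indeed, $\{T\}$ is nef, so $T\cdot S_\tau\geq0$ and $D\cdot S_\tau\geq0$. A cluster value $S_0$ as $\tau\to0$ is then a non-zero element of $\mathcal C$ with $D\cdot S_0\geq0$, against Lemma \ref{lem:cone}.

Fix $\tau$, and let $0<\delta<1$. Below, $C$ denotes constants independent of $\delta$, $k$ and $m$. Since $\{T\}$ is nef, there is a smooth function $\xi\leq0$ with $\theta+dd^c\xi\geq-\delta^2\omega$. By Lemma \ref{lem:basic} $(iii)$, there are also smooth functions $\psi_m\geq\psi$ which tend to $\psi$ almost everywhere and satisfy $\theta+dd^c\psi_m\geq-\omega/m$.

Take a smooth non-decreasing function $\lambda$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and put
\[
g_k(x):=\frac{\lambda(x)\,e^x}{1+e^{x-k}} .
\]
Then $0\leq g_k\leq\min(e^x,e^k)$ and $0\leq g_k'\leq g_k+C$. Define
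\[
y:=(1-\delta)\xi+\delta\tau\psi_D-\psi_m,\qquad S:=g_k(y)\,T,\qquad M:=\int_XS\wedge\omega^{n-1}.
\]
The function $g_k(y)$ is smooth on $X$ and vanishes near $\Supp D$. Since $\delta\tau\psi_D\geq\psi_D$, our assumption implies $\lim_k\lim_mM=\infty$. So we can choose $k$, and then $m$, such that
\[
M\geq\delta^{-2},\qquad\frac{e^k}{m}\int_XT\wedge\omega^{n-1}\leq1 .
\]

Outside $\Supp D$ we have
\[
dd^cy=(1-\delta)(\theta+dd^c\xi)+\delta(\theta-\tau\theta_D)-(\theta+dd^c\psi_m).
\]
Since $T$ is closed, Stokes' formula gives
\[
I:=\int_Xg_k'(y)\,\sq{\del y}\wedge T\wedge\omega^{n-2}=-\int_Xdd^cy\wedge S\wedge\omega^{n-2}.
\]
Since $T\cdot T=0$, we also have
\[
\int_X(\theta+dd^c\psi_m)\wedge S\wedge\omega^{n-2}\leq e^k\int_X\Big(\theta+dd^c\psi_m+\frac\omega m\Big)\wedge T\wedge\omega^{n-2}\leq1 .
\]
Combining these three formulae, we obtain
\begin{equation}\label{eq:energy}
I+\delta\int_X(\theta-\tau\theta_D)\wedge S\wedge\omega^{n-2}\leq\delta^2M+1\leq2\delta^2M .
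\end{equation}

The positive current $S^\delta:=S/M$ has mass one and the following three properties.
\begin{itemize}
\item By \eqref{eq:energy} and $I\geq0$, we have $\int_X(\theta-\tau\theta_D)\wedge S^\delta\wedge\omega^{n-2}\leq2\delta$.
\item It is almost closed. Indeed, \eqref{eq:energy} gives $I\leq C\delta M$. We have $dS=g_k'(y)\,dy\wedge T$, and $T$ has rank one. By the Cauchy--Schwarz inequality, the mass of $dS$ is at most
\[
CI^{1/2}\Big(\int_Xg_k'(y)\,T\wedge\omega^{n-1}\Big)^{1/2}\leq C\delta^{1/2}M .
\]
\item It is almost invariant. Indeed, locally $S(v,\overline v)\leq e^{y+\vp}\leq e^{\vp-\psi}\leq C$, so $S^\delta(v,\overline v)\leq C\delta^2$.
\end{itemize}
Any cluster value $S_\tau$ of $S^\delta$ as $\delta\to0$ is therefore closed, positive and invariant, and satisfies \eqref{eq:Stau}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:mero}]
By Proposition \ref{prop:estimate}, the function $e^{\psi_D}e^{\vp-\psi}|s|^2$ is locally integrable on $X$. Up to smooth functions, $\psi_D$ and $\vp-\psi$ are potentials of the divisors $D$ and $R$. Let $\sigma$ be the canonical section of an integral divisor $D'\geq D+R$. Then $\sigma s$ is square integrable on $X$. By Lemma \ref{lem:L2}, it is holomorphic on $X^0\setminus\Supp D'$. A square integrable holomorphic section extends across an analytic set, so $\sigma s$ is holomorphic on $X$.
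\end{proof}

\section{Proof of main theorems}

\subsection{The developing map}
We keep the assumptions of Theorem \ref{thm:main2}. Let $Z$ be the union of $\Supp R$ and the polar divisor of $s$, and put $U:=X^0\setminus Z$. The hypersurface $Z$ is invariant. For $\Supp R$ we know this already. A non-invariant pole of $s$ would be crossed by an open set of plaques, which contradicts Lemma \ref{lem:plaque}. Consequently, almost every good leaf is entirely contained in $U$.

On $U$ we have $dd^c\vp=e^\vp\sq{s}$, with $s$ holomorphic and nowhere zero. The right hand side is locally bounded, so $\vp$ is smooth by elliptic regularity. In particular all leaves in $U$ are hyperbolic.

The holomorphic distribution $\ker s$ is the kernel of the closed form $T$, so it is integrable. Locally we can write $s=g\,dx$, with $x$ a holomorphic submersion and $g$ a unit. Then $T=e^\ell\sq{dx}$ with $\ell:=\vp+\log|g|^2$. Since $T$ is closed, $\ell$ is a function of $x$. Since $dd^c\ell=T$, it satisfies $\ell_{x\overline x}=e^\ell$. By Liouville's theorem, $T$ is locally the pull-back of
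\[
\omega_\D:=\frac{2\sq{d\zeta}}{(1-|\zeta|^2)^2}
\]
by a holomorphic submersion to $\D$, which is unique up to $\Aut(\D)$. Analytic continuation gives a holomorphic submersion $f\colon\widetilde U\to\D$ with $f^*\omega_\D=T$, and a representation $\rho\colon\pi_1(U)\to\Aut(\D)$ for which $f$ is equivariant. Let $\Lambda$ be the image of $\rho$.

The map $f$ is a local isometry on the leaves. If $L\subset U$ is a good leaf, every component $\widetilde L$ of its preimage in $\widetilde U$ is complete. Hence $f|_{\widetilde L}\colon\widetilde L\to\D$ is an isomorphism.

\begin{lemma}\label{lem:descent}
Every meromorphic function $g$ on $\widetilde U$ with $dg\wedge df=0$ has the form $h\circ f$, with $h$ meromorphic on $\D$. If $g$ is non-constant and $\pi_1(U)$-invariant, then $\Lambda$ is discrete.
\end{lemma}

\begin{proof}
Every point has a neighborhood on which $g=h_0\circ f$, for a meromorphic function $h_0$ on a small disc. This neighborhood meets some $\widetilde L$ as above, and $g\circ(f|_{\widetilde L})^{-1}$ extends $h_0$ to $\D$. The extensions obtained from overlapping neighborhoods coincide, which gives $h$. If $g$ is invariant, then $h$ is $\Lambda$-invariant. A non-constant $h$ is injective on some small disc, so no non-trivial element of $\Lambda$ is close to the identity.
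\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}
Assume first that $\kappa(\KF)\geq1$. By \S\ref{sec:fibration}, $\kappa(\KF)=1$ and there is a fibration $\Phi$ as in Case I. Applying Lemma \ref{lem:descent} to the pull-back of a non-constant meromorphic function on $C$, we see that $\Lambda$ is discrete.

Otherwise $\kappa(\KF)=-\infty$, and we must show that $\Lambda$ is dense. If $\Lambda$ were discrete, a Poincar\'e series of large weight $m$ would give a non-zero $\Lambda$-invariant holomorphic $m$-differential on $\D$ of bounded hyperbolic norm. Its pull-back by $f$ restricts on the leaves to a non-zero section $\sigma$ of $\KF^m$ over $U$, with $|\sigma(v^{\otimes m})|^2\leq Ce^{m\vp}$. As $\vp$ is locally bounded above on $X$, the section $\sigma$ extends to $X$. This is impossible.

If $\Lambda$ is neither discrete nor dense, it fixes a point of $\overline\D$ or preserves a pair of points of $\del\D$. Then $\omega_\D$ has a $\Lambda$-invariant primitive of bounded hyperbolic norm. For the fixed point $0$, take $-2d^c\log(1-|\zeta|^2)$. For the fixed point $\infty$ of the upper half plane, take $-2d^c\log\operatorname{Im}\zeta$. For a pair of boundary points, take the mean of the two corresponding forms.

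Pulling back by $f$, we obtain a smooth form $\eta$ on $U$ with $d\eta=T$ and $|\eta|^2\leq C|T|$. So $\eta\in L^2(X)$. Since $X\setminus U$ is analytic, there are smooth functions $0\leq\lambda_k\leq1$ with compact support in $U$ such that $\lambda_k\to1$ on $U$ and $\|d\lambda_k\|_{L^2}\to0$. Then
\[
\int_XT\wedge\omega^{n-1}=\lim_k\int_U\lambda_k\,d\eta\wedge\omega^{n-1}=0,
\]
a contradiction. Hence $\Lambda$ is dense. \qed

\subsection{The projective case}
We use the following theorem of Corlette and Simpson \cite{CoS}, in the form given by Loray, Pereira and Touzet \cite[Corollary B]{LPT}.

\begin{theorem}\label{thm:CS}
Let $V$ be a smooth quasi-projective variety and $\pi_1(V)\to{\rm SL}_2(\C)$ a representation which is not virtually abelian. Then its projectivization factors through a morphism from $V$ to an orbicurve, or it is the pull-back of a tautological representation by a morphism from $V$ to a polydisc Shimura modular orbifold.
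\end{theorem}

Such an orbifold is the quotient of a polydisc by an arithmetic group, which comes from a form of ${\rm PGL}_2$ over a totally real number field. Its tautological representations correspond to the real places of this field. The non-unitary ones are the actions on the factors of the polydisc.

\begin{proposition}\label{prop:modular}
In Case II of Theorem \ref{thm:main2}, assume that $X$ is projective. Then there are an irreducible arithmetic lattice $\Gamma\subset\Aut(\D)^m$ with $2\leq m\leq n$, and a dominant morphism $\Psi\colon U\to\D^m/\Gamma$. Its lift $(\Psi_1,\dots,\Psi_m)\colon\widetilde U\to\D^m$ can be chosen so that $\Psi_1=f$ and $\Psi_2,\dots,\Psi_m$ are constant along the leaves.
\end{proposition}

\begin{proof}
Let $V\subset U$ be a Zariski open set on which $\F$ has a global generator $v$. The map $v(f)^{-1/2}(f,1)\colon\widetilde V\to\C^2$ is equivariant under a lift of $\rho|_{\pi_1(V)}$ to ${\rm SL}_2(\C)$. As $\pi_1(V)\to\pi_1(U)$ is surjective and $\Lambda$ is dense, Theorem \ref{thm:CS} applies.

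Suppose that $\rho|_{\pi_1(V)}$ factors through an orbicurve. On each component of a general fiber, $f$ is then single-valued and bounded, hence constant. This gives a non-constant rational function $g$ with $dg\wedge df=0$, which contradicts Lemma \ref{lem:descent}. So the second alternative holds.

{\it Step 1: the map $\Psi$.} Let $k$ be the field generated by the traces of $\operatorname{Ad}\Lambda$. It is a subfield of the totally real field of the Shimura orbifold, and these traces are algebraic integers. Let $B$ be the invariant quaternion algebra of $\Lambda$ over $k$. The group $\Lambda$ normalizes an order of $B$ (see \cite[\S3.3 and Chapter 8]{MR}). The elements of totally positive norm in the normalizer of this order define an irreducible arithmetic lattice $\Gamma\subset\Aut(\D)^m$, with one factor for each real place of $k$ at which $B$ splits.

Each of these places extends to a place corresponding to a non-unitary tautological representation, and thus to a factor of the polydisc. We obtain holomorphic maps $\Psi_j\colon\widetilde V\to\D$, equivariant under Galois conjugates $\rho_j$ of $\rho$, such that $(\rho_1,\dots,\rho_m)$ takes values in $\Gamma$. We number them so that $\rho_1$ is conjugate to $\rho$ in ${\rm PSL}_2(\C)$. By the definition of $k$, the $\rho_j$ have different trace functions, so they are pairwise non-conjugate.

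The $\rho_j$ have the same kernel as $\rho$, so they factor through $\pi_1(U)$. By Riemann's extension theorem, the $\Psi_j$ define equivariant holomorphic maps on $\widetilde U$. The induced map $\Psi\colon U\to\D^m/\Gamma$ is algebraic by Borel's theorem \cite{Bo}.

{\it Step 2: $\Psi_1$ is not constant along the leaves.} The conjugation between $\rho_1$ and $\rho$ preserves the unit circle, which is the only circle invariant under a dense subgroup of $\Aut(\D)$. Composing $\Psi_1$ with it, and if necessary with the reflection in the circle, we get a $\rho$-equivariant map $\Psi_1'\colon\widetilde U\to\D$ which is holomorphic or antiholomorphic.

The hyperbolic distance between $f$ and $\Psi_1'$ is a function $d$ on $U$. On a smooth algebraic curve in $U$ both maps are harmonic, so $d$ is subharmonic there. By the Schwarz lemma, $d=O(\log\log|x|^{-1})$ near a puncture $x=0$ of the curve. Thus $d$ is constant on each such curve, and hence on $U$. If $\Psi_1$ were constant along the leaves, $d$ would be unbounded on a good leaf.

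{\it Step 3: the factors which are not constant along the leaves.} Suppose that $v(\Psi_j)\not\equiv0$. Then
\[
\vp':=\log\frac{2|v(\Psi_j)|^2}{(1-|\Psi_j|^2)^2}
\]
is a psh weight on $\KF|_U$. By the Schwarz lemma on good leaves and by continuity, $\vp'\leq\vp$ on $U$. So $\vp'$ extends to a psh weight on $X$. The absolutely continuous part of $dd^c\vp'$ is $\Psi_j^*\omega_\D$. Proposition \ref{prop:s} $(ii)$ gives $d\Psi_j\wedge df=0$.

By Lemma \ref{lem:descent}, $\Psi_j=h\circ f$ for a non-constant holomorphic map $h\colon\D\to\D$, which intertwines $\rho$ and $\rho_j$. The function $h^*\omega_\D/\omega_\D$ is invariant under the dense group $\Lambda$, so it is constant. Comparing curvatures shows that the constant is $1$. Hence $h\in\Aut(\D)$ and $\rho_j$ is conjugate to $\rho$. This forces $j=1$.

By Steps 2 and 3, we may assume that $\Psi_1=f$, and the other $\Psi_j$ are constant along the leaves. Since $\Lambda$ is not discrete, $m\geq2$. The image of a good leaf is a whole tautological leaf, which is dense because $\Gamma$ is irreducible. So $\Psi$ is dominant, and $m\leq n$.
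\end{proof}

\subsection{Proof of Theorem \ref{thm:main1} and Corollary \ref{cor:main}}
Let $\pi\colon Y\to X$ be a projective resolution on which the induced foliation $\F_Y$ has a hyperbolic leaf. Since $\F$ has canonical singularities, $K_{\F_Y}=\pi^*\KF+E$ with $E$ effective and exceptional. Thus $\kappa(K_{\F_Y})=\kappa(\KF)$.

As $X$ is normal, psh weights on $\KF$ extend across subsets of codimension two. So every closed positive current in $c_1(K_{\F_Y})$ dominates $[E]$. The class $\alpha:=c_1(\pi^*\KF)$ is nef of numerical dimension one. Hence $(Y,\F_Y)$ satisfies {\bf Condition $(*)$}. Theorem \ref{thm:main1} now follows from Theorem \ref{thm:main2} and Proposition \ref{prop:modular}.

For the corollary, suppose that $\F_Y$ has no hyperbolic leaf. Then either $Y$ is uniruled, or all leaves are uniformized by $\C$. In the latter case, their universal coverings over a small transversal form a product $\D^{n-1}\times\C$ \cite[\S8]{B3}. In both cases there is a meromorphic map $\D^{n-1}\times\C\dashrightarrow Y$ of maximal rank. This is impossible when $Y$ is of general type \cite{KO}. \qed

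\section{Examples}

\subsection{Non-parabolic foliations}

\begin{example}
Let $C$ be a compact Riemann surface of genus at least two and $Y$ a projective manifold. The foliation of $C\times Y$ by the curves $C\times\{y\}$ is in Case I.

Let $\Gamma\subset\Aut(\D)^m$, $m\geq2$, be a cocompact torsion-free irreducible lattice. Let $X$ be the product of $\D^m/\Gamma$ with a projective manifold, or the projectivization of a flat vector bundle on $\D^m/\Gamma$. The tautological foliation lifts horizontally to a non-singular foliation by curves $\F$ on $X$. The class $c_1(\KF)$ is represented by the pull-back of $\omega_\D$ from the first factor, so $\KF$ is nef with $\nu(\KF)=1$. The group $\Lambda$ is the first projection of $\Gamma$, which is dense. So $\F$ is in Case II, and every pair $2\leq m\leq n$ occurs in Theorem \ref{thm:main1} $(ii)$. \qed
\end{example}

\subsection{A parabolic foliation}

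\begin{example}\label{ex:parabolic}
Let $A$ be an elliptic curve, $\widehat A$ its dual, and $\mathcal P$ the Poincar\'e bundle on $A\times\widehat A$. The complement of the zero section of $\mathcal P$ is a family $G\to\widehat A$ of extensions of $A$ by $\C^*$. It acts fiberwise on $\overline G:=\mathbb P(\mathcal P\oplus\mathcal O)$. Its bundle of Lie algebras is an extension
\[
0\to\mathcal O_{\widehat A}\to\mathfrak g\to\mathcal O_{\widehat A}\to0 .
\]
This extension does not split, since a splitting would give a section of the universal vector extension of $\widehat A$. So the surface $W$ of lines in $\mathfrak g$ is Serre's ruled surface. The line bundle $\mathcal O_W(1)$ is nef, with $\nu=1$ and $\kappa=0$ (see \cite[Example 1.7]{DPS}).

On the projective fourfold $X:=\overline G\times_{\widehat A}W$, the tautological line $\mathcal O_W(-1)\subset\mathfrak g$ acts by vector fields. These vanish only where the line is tangent to $\C^*$ and the point of $\overline G$ lies outside $G$, which is a set of codimension two. They define a foliation $\F$ whose canonical bundle is the pull-back of $\mathcal O_W(1)$. At a singular point, the linear part of a generator has exactly one non-zero eigenvalue, so the singularities are canonical by the criterion of \cite{MP}.

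Thus $\KF$ is nef, $\nu(\KF)=1$ and $\kappa(\KF)=0$. Neither alternative of Theorem \ref{thm:main1} holds. The leaves are orbits of one-parameter subgroups, so none of them is hyperbolic. \qed
\end{example}

\end{document}
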